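# The classical complexity of low-rank singular value transformation

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $H$ be a Hermitian matrix with $\|H\|\le1$ and $\|H\|_F\le F$, given by sampling and query access. Let $p$ be a bounded polynomial of degree $d$. The best known classical algorithm for approximating $p(H)b$, due to Bakshi and Tang, takes time $\tilde O(d^{11}F^4/\varepsilon^2)$. We show that the complexity is $\tilde\Theta(d^4F^4/\varepsilon^2)$.

We also determine the complexity of estimating $u^*p(H)b$ when $d$ is at least polylogarithmic in $F$. In the normalization $\|H\|\le1/2$ used by quantum algorithms, it is $\tilde\Theta(d^4F^4+d^2F^2/\varepsilon^2)$. The lower bound gives a quartic quantum speedup for a decision problem. The algorithms build on the single-entry sampling idea of Tan, Zhang, Ma and Liu.

## 1. Introduction

### 1.1 The problem

Sampling and query (SQ) access to a vector $v$ lets us read an entry, read $\|v\|$, or draw $i$ with probability $|v_i|^2/\|v\|^2$. SQ access to a matrix means SQ access to each row $H_i$ and to the vector of row norms. This is the classical counterpart of the QRAM input model [Tan].

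We are given SQ access to a nonzero Hermitian $H\in\mathbb C^{n\times n}$ and to unit vectors $b,u$. We are also given the Chebyshev coefficients of a polynomial $p$ of degree at most $d$, with $|p|\le1$ on $[-1,1]$. Throughout, $\|H\|\le1$, $\|H\|_F\le F$, $d,F\ge2$ and $0<\varepsilon<1$.

- **Vector problem.** Output a scalar $\alpha$ and an explicit sparse vector $w$ such that $y=\alpha b+Hw$ satisfies $\|y-p(H)b\|\le\varepsilon$.
- **Overlap problem.** Estimate $u^*p(H)b$ within $\varepsilon$.

Algorithms must succeed with probability $0.9$. Arithmetic and SQ operations have unit cost. Tildes hide powers of $\log(dF/\varepsilon)$ and no dependence on $n$. The letters $c,C$ denote positive absolute constants.

### 1.2 Previous results

**Algorithms.** Chia et al. [CGL+] solved the vector problem in time $\tilde O(d^{22}F^6/\varepsilon^6)$. Bakshi and Tang [BT] solved both problems in time $\tilde O(d^{11}F^4/\varepsilon^2)$, after linear-time preprocessing. They ask how large the quantum–classical gap is, and note that their techniques cannot go below $d^5$.

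For consistent linear systems with relative error $\varepsilon$, the best bound is $\tilde O(\kappa_F^4\kappa^2/\varepsilon^2)$ [SM, CKR+]. Here $\kappa_F=\|A\|_F\|A^+\|$ and $\kappa=\|A\|\|A^+\|$.

When $\|H\|\le1/2$, quantum singular value transformation estimates overlaps with $\tilde O(dF/\varepsilon)$ queries [GSLW; BT, §1.1].

**Lower bounds.** Mande and Shao [MS] proved lower bounds quadratic in $F$ for regression, Hamiltonian simulation and related tasks. Chakrabarti, Herman, Kim and Ozgul [CHKO] recently proved $\Omega(F^4/\log F)$ for *sampling* from the output, at fixed condition number and accuracy. They state that their results do not cover scalar quantities such as quadratic forms. Menand, Waingarten and Woodruff [MWW] proved a quartic bound for estimating the whole spectrum, in a weaker model with no sampling inside rows.

### 1.3 New results

**Theorem 1 (vectors).** The vector problem can be solved in time $\tilde O(d^4F^4/\varepsilon^2)$. The output $w$ has $\tilde O(d^2F^2/\varepsilon^2)$ nonzero entries. A sample from $|y_i|^2/\|y\|^2$ takes expected time $\tilde O(d^4F^4/(\varepsilon^2\|y\|^2))$.

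For $\varepsilon\le c$, every algorithm needs $\Omega(d^4F^4/\varepsilon^2)$ queries, even if $\|H\|\le1/2$.

**Theorem 2 (overlaps).** The overlap problem can be solved in time
$$\tilde O\Big(d^4F^4+\frac{d^2F^2}{\varepsilon^2}\Big)\ \text{ if }\|H\|\le\tfrac12,\qquad \tilde O\Big(d^4F^4+\frac{d^4F^2}{\varepsilon^2}\Big)\ \text{ if }\|H\|\le1 .$$
For $\varepsilon\le c$ and $d\ge C\log^8F$, both bounds are optimal in query complexity up to logarithmic factors. For such $d$, estimating one specified entry of $p(H)$ within $1/4$ already takes $\tilde\Omega(d^4F^4)$ queries.

Put $Q=dF$ and suppose $\|H\|\le 1/2$. The classical cost is then $\tilde\Theta(Q^4+Q^2/\varepsilon^2)$, against the quantum bound $\tilde O(Q/\varepsilon)$. The gap between these bounds is quartic at constant accuracy and quadratic once $\varepsilon\le1/Q$.

**Theorem 3 (least squares).** Suppose we have SQ access to $A$, $A^*$ and $b$, and a lower bound $\sigma$ on the nonzero singular values of $A$. Put $\kappa_F=\|A\|_F/\sigma$ and $x_\star=A^+b$. In time $\kappa_F^4\varepsilon^{-2}\operatorname{polylog}(\kappa_F/\varepsilon)$ we can find a sparse $w$ with
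$$\|A^*w-x_\star\|\le\varepsilon\big(\|x_\star\|+\|b-Ax_\star\|/\sigma\big).$$

This removes the factor $\kappa^2$ from [SM, CKR+] and allows inconsistent systems. Likewise, using the polynomials of [BT] in Theorem 1 replaces $t^{11}$ by $t^4$ for Hamiltonian simulation, and $\sigma^{-11}$ by $\sigma^{-4}$ for recommendation systems.

### 1.4 Ideas and credit

Tan, Zhang, Ma and Liu [TZML] treat a bilinear form as a double sum. Their method samples a coordinate to update and then a single term of the inner product that the update needs. A step costs $O(1)$, and row and column norms control its variance.

We run the Chebyshev recurrence in this way, with fresh samples at every step. The errors are then martingale differences, so their squares add. We also discard unimportant coordinates by an unbiased thinning procedure. Thinning separates the $F^4$ term from the $\varepsilon^{-2}$ term.

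Sampling both rows and columns was used for regression in [GST, SM, CKR+]. Unbiased thinning is familiar from particle filters [FC] and randomized iteration [LW]. Lemma 6 is close to estimates in [BT].

The quartic lower bound draws on Fourier growth bounds for decision trees [SSW, GTW] and on the hybrid argument of Raz and Tal [RT]. As in [CHKO], we place sign matrices in a block bidiagonal system.

## 2. Thinning

Let $q$ be a distribution on indices that we can sample and evaluate. For each $i$ in its support, suppose a unit-cost oracle returns independent copies of a complex variable $X_i$. Write
$$f_i=\mathbb EX_i,\qquad M_i=\mathbb E|X_i|^2,\qquad \bar M=\sum_iq_iM_i,\qquad v=(\sqrt{q_i}f_i)_i .$$
Fix $R=2^J$ with $J\ge1$, and an integer $s\ge R$.

**Procedure Thin.**

1. Draw $i_1,\dots,i_s$ independently from $q$, and set each weight $W_a=1$. Call $a$ *alive* while $W_a>0$.
2. For $h=1,\dots,J$, put $n_h=s2^{-h}$. For each alive $a$, let $\xi_a$ be the mean of $2^h$ fresh calls at $i_a$. With $0/0=0$, set
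$$P_a=\min\Big\{1,\ n_h\Big(\frac{W_a}{\sum_{a'}W_{a'}}+\frac{W_a|\xi_a|^2}{\sum_{a'}W_{a'}|\xi_{a'}|^2}\Big)\Big\}.$$
Independently replace each such $W_a$ by $W_a/P_a$ with probability $P_a$, and by $0$ otherwise.
3. For each survivor, let $\eta_a$ be the mean of $R$ fresh calls at $i_a$, and put $Z_a=W_a\eta_a/(s\sqrt{q_{i_a}})$. Output the list representing $\hat v=\sum_aZ_ae_{i_a}$.

**Lemma 4.** Thin takes expected time $O(sJ)$, and $\mathbb E\hat v=v$. Let $N$ be the number of survivors, and put
$$B_i=4R\|v\|^2+2J\bar M+(2J+3)M_i .$$
For every fixed vector $g$,
$$\mathbb E|g^*(\hat v-v)|^2\le\frac1s\sum_i|g_i|^2B_i,\tag{1}$$
$$\mathbb E\Big[N\sum_a|Z_a|^2|g_{i_a}|^2\Big]\le\frac3R\sum_i|g_i|^2B_i,\tag{2}$$
$$\mathbb E\sum_a|Z_a|\sqrt{q_{i_a}}\le(\|v\|^2+\bar M/R)^{1/2}.\tag{3}$$

*Proof.* In round $h$ we have $\sum_aP_a\le2n_h$. So every round, and the last step, has expected cost $O(s)$.

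For the analysis, draw all the means $\xi_a$ and $\eta_a$ in advance, including those never used. The data attached to different $a$ are independent. Let $\mathcal G$ be generated by all these data. Given $\mathcal G$, both $W_a$ and $W_aW_{a'}$ for $a\ne a'$ are martingales over the rounds. Hence at every round
$$\mathbb E[W_a\mid\mathcal G]=\mathbb E[W_aW_{a'}\mid\mathcal G]=1.\tag{4}$$
This gives unbiasedness and (3). It also shows that the variables $Z_a\bar g_{i_a}$ are uncorrelated.

In round $h$, the conditional expected increase of $W_a^2$ is $D_a=W_a^2(1/P_a-1)$, with $D_a=0$ if $a$ is dead. Since $n_h\ge1$, the definition of $P_a$ gives
$$D_a\le\frac1{n_h}\sum_{a'\ne a}W_aW_{a'},\qquad D_a|\xi_a|^2\le\frac1{n_h}\sum_{a'\ne a}W_aW_{a'}|\xi_{a'}|^2 .$$
Write $\mathbb E_i$ for expectation given $i_a=i$. By (4),
$$\mathbb E_iD_a\le2^h,\qquad \mathbb E_i[D_a|\xi_a-f_i|^2]\le M_i,\qquad \mathbb E_i[D_a|\xi_a|^2]\le2^h\|v\|^2+\bar M .$$
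Use $|f_i|^2\le2|\xi_a|^2+2|\xi_a-f_i|^2$ and sum over $h$. The final weight satisfies
$$\mathbb E_iW_a^2\le2R,\qquad |f_i|^2\,\mathbb E_iW_a^2\le M_i+4R\|v\|^2+2J(\bar M+M_i).$$
Given $i_a=i$, the variable $\eta_a$ is independent of $W_a$ and has second moment at most $|f_i|^2+M_i/R$. Thus $\mathbb E_i|W_a\eta_a|^2\le B_i$, and
$$\mathbb E\sum_a|Z_a|^2|g_{i_a}|^2\le\frac1s\sum_i|g_i|^2B_i .$$
This proves (1).

For (2), condition on $\mathcal G$, on all earlier rounds, and on the last coin of $a$. This fixes $Z_a$, and the conditional mean of $N$ is at most $1+2s/R\le3s/R$. ∎

## 3. Running a recurrence on single entries

A straight-line *program* that starts from $b$, takes linear combinations, and multiplies by $H$ a total of $K$ times can be written as
$$v_k=\alpha_kb+\sum_{l<k}c_{kl}Hv_l,\qquad k=1,\dots,K+1 .$$
Here $v_1,\dots,v_K$ are the vectors that get multiplied, and $v_{K+1}$ is the output. Our programs have $O(K)$ operations, so their coefficients can be tabulated in time $O(K^2)$.

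Define the *sensitivities* by
$$\Gamma_{kl}(x)=c_{kl}+x\sum_{l<j<k}c_{kj}\Gamma_{jl}(x).$$
Adding an error $e$ to the product $Hv_l$ changes $v_k$ by $\Gamma_{kl}(H)e$. Note that $c_{kl}=\Gamma_{kl}(0)$.

Let $\|\cdot\|_I$ be the supremum norm on an interval containing the spectrum of $H$. Choose $m,S\ge1$ and $m',S',\nu$ such that
$$m\ge\max_{k\le K}\sum_l|\Gamma_{kl}(0)|,\qquad m'\ge\sum_l|\Gamma_{K+1,l}(0)|,$$
$$S\ge\max_{k\le K+1}\sum_l\|\Gamma_{kl}\|_I^2,\qquad S'\ge\sum_l\|x\,\Gamma_{K+1,l}\|_I^2,$$
and such that $\|v_k\|\le\nu$ and $|\alpha_k|\le mF\nu$ for $k\le K$.

For a vector $w$ stored as a list, define its *mass* as $\Lambda(w)=\sum_j|w_j|\|H_j\|$, summed over the list.

**Proposition 5.** Let $J\ge1$ be the least integer with $R=2^J\ge500Jm^2F^2$, and let $s\ge10RSF^2$. In expected time $O(K^2+KsJ)$, without knowing $\nu$, we can compute $w$ such that $y=\alpha_{K+1}b+Hw$ satisfies
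$$\mathbb E\|y-v_{K+1}\|^2\le\frac{10\nu^2RSF^2}s,\qquad \mathbb E|u^*(y-v_{K+1})|^2\le\frac{10\nu^2RS'}s,$$
and $\mathbb E\Lambda(w)\le3m'F\nu$.

*Proof.* Put $q_i=\frac12(|b_i|^2+\|H_i\|^2/\|H\|_F^2)$. Coordinates with $q_i=0$ vanish throughout. Suppose the lists $\hat v_l$ have been built for $l<k$, with lengths $N_l$. Define, without computing it,
$$\tilde v_k=\alpha_kb+\sum_{l<k}c_{kl}H\hat v_l .$$

Put $m_k=\sum_l|c_{kl}|$. The oracle at $i$ chooses $l$ with probability $|c_{kl}|/m_k$, and then a uniform item $(i_a,Z_a)$ of list $l$. It returns
$$X_i=\frac1{\sqrt{q_i}}\Big(\alpha_kb_i+m_k\frac{c_{kl}}{|c_{kl}|}N_lZ_aH_{i,i_a}\Big).$$
The second term is omitted if $m_k=0$ or the list is empty. This oracle reads one entry of $H$, takes $O(1)$ time with an alias table, and has mean $\tilde v_k(i)/\sqrt{q_i}$. Apply Thin to it to obtain $\hat v_k$. At the end, output $w=\sum_lc_{K+1,l}\hat v_l$, so that $y=\tilde v_{K+1}$.

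We apply Lemma 4 conditionally on the earlier lists, so its quantities $B_i$ are random. We claim that at each level, for every $i$,
$$\mathbb EB_i\le B:=10R\nu^2 .$$
Assume this at all levels below $k$. The errors $\zeta_l=\hat v_l-\tilde v_l$ are martingale differences, and
$$\tilde v_k-v_k=\sum_{l<k}\Gamma_{kl}(H)H\zeta_l .\tag{5}$$
Applying (1) to each row of a fixed matrix $G$ gives $\mathbb E\|G\zeta_l\|^2\le\|G\|_F^2B/s$. Therefore
$$\mathbb E\|\tilde v_k-v_k\|^2\le SF^2B/s\le\nu^2 .\tag{6}$$
For $k\le K$, this gives $\mathbb E\|\tilde v_k\|^2\le2\nu^2$. Next, (2) gives
$$\mathbb EM_i\le4|\alpha_k|^2+2m^2\cdot\frac{3B}R\cdot\frac{\|H_i\|^2}{q_i}\le124m^2F^2\nu^2 .$$
Hence
$$\mathbb EB_i\le8R\nu^2+124(4J+3)m^2F^2\nu^2\le B,$$
which proves the claim.

The first conclusion is (6) with $k=K+1$. The second follows from (5) and (1), because $\|u^*\Gamma(H)H\|\le\|x\Gamma\|_I$. The third follows from (3) and $\|H_j\|\le F\sqrt{2q_j}$. ∎

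## 4. The algorithms

For the plain Chebyshev recurrence, $m$ is of order $d$ because of its behavior at $x=0$. Its parameter $S$ is of order $d^3$ because of its behavior at $x=\pm1$. We split the spectrum so that no program pays both costs.

### 4.1 Polynomial tools

Let $T_k,U_k$ be the Chebyshev polynomials, with $U_{-1}=0$ and $U_{-2}=-1$.

**Lemma 6.** Let $g=\sum_{k=0}^Da_kT_k$ satisfy $|g|\le1$ on $[-1,1]$, with $D\ge2$. For $0\le l\le l'\le D$ and $j\in\{l,l+1\}$, put $P=\sum_{k=l}^{l'}a_kU_{k-j}$. Then on $[-1,1]$,
$$|P(x)|\le C\log D\cdot\min\{D,(1-x^2)^{-1/2}\}.$$
If also $|g(x)|\le\delta$ for $2\delta\le|x|\le1$, then $|xP(x)|\le C\delta\log D$ for $|x|\le1/2$.

*Proof.* Put $E(\theta)=\sum_{k=l}^{l'}a_ke^{ik\theta}$. Up to $O(|a_0|)$, this is twice a block of consecutive terms in the Fourier series of $g(\cos\theta)$. The Dirichlet kernel has $L^1$ norm $O(\log D)$, so $|E|=O(\log D)$. Also
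$$2i\sin\theta\,P(\cos\theta)=e^{i(1-j)\theta}E(\theta)-e^{-i(1-j)\theta}E(-\theta).$$
This bounds $\sqrt{1-x^2}\,|P|$. Schur's inequality, $\|P\|_\infty\le(D+1)\|\sqrt{1-x^2}\,P\|_\infty$, completes the first claim.

Under the extra hypothesis, the integral formula for the coefficients gives $a_k=O(\delta)$. Moreover $|xg(x)|\le2\delta$. Apart from $O(1)$ terms of size $O(\delta)$, the function $\cos\theta\,E(\theta)$ is twice a Fourier block of $\cos\theta\,g(\cos\theta)$. It is therefore $O(\delta\log D)$, and the displayed identity finishes the proof. ∎

**Lemma 7.** For $0<\delta,\tau\le1/2$, there is an even polynomial $\chi$ of degree $O(\delta^{-1}\log(1/\delta\tau))$ such that:

- $0\le\chi\le1$ on $[-2,2]$;
- $\chi\ge1-\tau$ for $|x|\le\delta$;
- $\chi\le\tau$ for $2\delta\le|x|\le2$.

*Proof.* Let $\omega(x)=T_N\big(1+(\delta^2/4-x^2)/8\big)^2$. It is at most $1$ for $\delta/2\le|x|\le4$, and at least $e^{cN\delta}/4$ for $|x|\le\delta/4$. Take $N=\lceil C\delta^{-1}\log(1/\delta\tau)\rceil$. Then all but a fraction $\tau$ of $\int_{-4}^4\omega$ lies in $[-\delta/2,\delta/2]$. Set
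$$\chi(x)=\int_{x-3\delta/2}^{x+3\delta/2}\omega\ \Big/\int_{-4}^4\omega .\qquad∎$$

The coefficients can be computed in time quadratic in the degree.

To *apply a filter* $\psi$ with $|\psi|\le1$ on $[-2,2]$, we expand it in the polynomials $T_j(x/2)$ and run their three-term recurrence. For $|x|\le1$, the intermediate values are bounded by the input, and their sensitivities are $O(1)$. By Lemma 6, the sensitivities of the result are logarithmic in the degree.

### 4.2 A damped Chebyshev program

Let $g=\sum_{k=0}^Da_kT_k$ be bounded by $1$ on $[-1,1]$, with $D=\tilde O(d)$. Let $\ell=O(d)$ be a positive integer. Let $\psi,\rho$ be filters of degree $\tilde O(\ell)$ with values in $[0,1]$ on $[-2,2]$. Consider this program.

- In step $0$, set $z_0=\psi(H)b$ and $z_0'=Hz_0$.
- In step $k=1,\dots,D$, set $(z_k,z_k')=(2Hz_{k-1}-z_{k-1}',\,z_{k-1})$. If $\ell$ divides $k$, then apply $\rho(H)$ to both components.
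- Output $\sum_ka_kz_k$.

Then $z_k=(\psi\rho^{\lfloor k/\ell\rfloor}T_k)(H)b$. There are $K=\tilde O(d)$ products, and $\tilde O(\ell)$ of them lie in any $\ell$ consecutive steps. Every multiplied vector is a polynomial bounded by $1$ on $[-1,1]$ applied to $b$. So we may take $\nu=1$.

Fix $x\in[-1,1]$. A unit error in a product of step $l$ changes the values in that step, including $(z_l,z_l')$, by $\tilde O(1)$. An error $(e,e')$ in $(z_l,z_l')$ changes $z_k$ by
$$\rho(x)^{\lfloor k/\ell\rfloor-\lfloor l/\ell\rfloor}\big(U_{k-l}(x)e-U_{k-l-1}(x)e'\big).\tag{7}$$
For $z_k'$, both indices of $U$ decrease by one.

The powers of $\rho(x)$ in (7) lie in $[0,1]$ and are nonincreasing in $k$. Summation by parts therefore bounds the effect on the output by the partial sums of Lemma 6. Together with $|U_j(x)|\le\min\{j+1,(1-x^2)^{-1/2}\}$, this gives four facts.

**(a)** All sensitivities are $\tilde O(d)$ on $[-1,1]$ and $\tilde O(1)$ on $[-\frac12,\frac12]$. In particular $m,m'=\tilde O(d)$.

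**(b)** If $\rho(0)\le1/2$, then $m=\tilde O(\ell)$. Indeed, at $x=0$ the bound from (7) halves every $\ell$ steps.

**(c)** If $\ell=1$ and $\rho\le1/2$ for $\frac12\le|x|\le1$, then all sensitivities are $\tilde O(1)$ on $[-1,1]$. This uses $|a_k|\le2$ and $\sum_j(j+1)2^{-j}<\infty$.

**(d)** If $|g|\le\delta$ for $2\delta\le|x|\le1$, and $I=[-\frac12,\frac12]$, then $S'=\tilde O(d\delta^2)$.

### 4.3 Upper bounds in Theorems 1 and 2

Put $\tau=(\varepsilon/Cd)^4$ and $j_*=\lceil\log_2d\rceil$. Let $\chi_j$ be the polynomial of Lemma 7 for $\delta=2^{-j}$. We use the following programs. The last three columns follow from (a)–(d), up to logarithmic factors.

| Case | $g$ | $\psi$ | $\rho$ | $\ell$ | $m$ | $S$ | $S'$ |
|---|---|---|---|---|---|---|---|
| norm $\le1$ | $\chi_4p$ | $\chi_3$ | $\chi_2$ | $1$ | $d$ | $d$ | $d$ |
| norm $\le1$ | $(1-\chi_4)p$ | $1-\chi_5$ | $1-\chi_6$ | $1$ | $1$ | $d^3$ | $d^3$ |
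| norm $\le\frac12$, for $1\le j<j_*$ | $(\chi_j-\chi_{j+1})p$ | $1-\chi_{j+2}$ | $1-\chi_{j+3}$ | $2^j$ | $2^j$ | $d$ | $d/4^j$ |
| norm $\le\frac12$ | $\chi_{j_*}p$ | $1$ | $1$ | $1$ | $d$ | $d$ | $1/d$ |

In every row, each $x\in[-1,1]$ satisfies both of the following:

- $|g(x)|\le\tau$ or $\psi(x)\ge1-\tau$;
- $\psi(x)\le\tau$ or $\rho(x)\ge1-\tau$.

So the program computes $g(H)b$ within $O(D^2\tau)$. The first two choices of $g$ sum to $p$. The remaining choices sum to $\chi_1p$, which is within $\tau$ of $p$ on $[-\frac12,\frac12]$. In either case, the $O(\log d)$ exact outputs sum to $p(H)b$ within $\varepsilon/10$.

Every row has $m^2S=\tilde O(d^3)$. The first two rows have $m^2S'=\tilde O(d^3)$, and the others have $m^2S'=\tilde O(d)$. Apply Proposition 5 to each program, with
$$s=\tilde O(m^2SF^4/\varepsilon^2)\ \text{ for vectors},\qquad s=\tilde O(m^2SF^4+m^2S'F^2/\varepsilon^2)\ \text{ for overlaps},$$
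and add the results. Since $K=\tilde O(d)$, the expected running times are as claimed.

By Markov's inequality, with probability $0.95$ we obtain $\alpha b+Hw$ within the stated time, with the relevant error at most $\varepsilon/2$ and with $\Lambda=\Lambda(w)=\tilde O(dF)$. Also $|\alpha|=\tilde O(1)$.

Now draw an item $j$ of $w$ with probability $|w_j|\|H_j\|/\Lambda$. The vector
$$V=\Lambda\,\frac{w_j}{|w_j|}\,\frac{He_j}{\|H_j\|}$$
has mean $Hw$ and norm $\Lambda$.

For overlaps, also draw $i$ with probability $|u_i|^2$. The variable $(\alpha b_i+V_i)/u_i$ has mean $u^*(\alpha b+Hw)$ and second moment at most $(|\alpha|+\Lambda)^2$. Averaging $\tilde O(d^2F^2/\varepsilon^2)$ copies completes the algorithm.

For vectors, average $t=\tilde O(d^2F^2/\varepsilon^2)$ copies of $V$. This gives the claimed sparsity. It also writes $y=\sum_{j=0}^t\gamma_jh_j$, where the $h_j$ are unit vectors with SQ access and $\Lambda'=\sum_j|\gamma_j|=\tilde O(dF)$.

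To sample from $y$, use rejection sampling as in [Tan]. Draw $j$ with probability $|\gamma_j|/\Lambda'$, and then $i$ with probability $|h_j(i)|^2$. Accept with probability
$$\frac{|y_i|^2}{\Lambda'\sum_j|\gamma_j||h_j(i)|^2},$$
which is at most $1$ by Cauchy–Schwarz. A trial costs $O(t)$ and succeeds with probability $\|y\|^2/\Lambda'^2$. ∎

### 4.4 Proof of Theorem 3

Scale so that $\|b\|=1$. Put
$$H=\frac1{2\|A\|_F}\begin{pmatrix}0&A\\A^*&0\end{pmatrix},$$
and identify $b$ with $(b,0)$. Then $\|H\|\le1/2$, we may take $F=2$, and $H^+b=(0,2\|A\|_Fx_\star)$. The nonzero eigenvalues have magnitude at least $1/(2\kappa_F)$.

Take $\chi$ from Lemma 7 with $\delta=1/(4\kappa_F)$ and $\tau=\varepsilon/10$. Write $1-\chi=\sum_{k\le D}a_kT_k$, where $D=O(\kappa_F\log(2\kappa_F/\varepsilon))$. Define
$$V_k(x)=\frac{T_k(x)-T_k(0)}x,\qquad g=\sum_ka_kV_k=\frac{\chi(0)-\chi(x)}x .$$
Since $g$ is odd, $g(0)=0$. Hence $\|g(H)b-H^+b\|\le2\tau\|H^+b\|$.

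Compute $g(H)b$ by the recurrence
$$V_0=0,\qquad V_1=1,\qquad V_{k+1}=2xV_k-V_{k-1}+2T_k(0).$$
Its internal sensitivities are $2U_j(x)$, and Lemma 6 bounds those of the output. So we may take $m=2D$ and $m',S=O(D\log D)$.

We have $|V_k(x)|\le2/|x|$ and $|V_k(0)|\le D$. Thus Proposition 5 applies with
$$\nu=2\|H^+b\|+D\|b-Ax_\star\|\ge1 .$$
With probability $0.9$, it gives error $\varepsilon'\nu$ in time $D^4\varepsilon'^{-2}\operatorname{polylog}D$. Take $\varepsilon'=c\varepsilon\kappa_F/D$, keep the lower block of the output, and divide by $2\|A\|_F$. ∎

## 5. The quartic lower bound for one entry

Notation from Sections 2–4 is reused from here on, and $m$ counts queries.

In all our hard instances, the magnitudes of the entries are fixed and only the signs are random. Norm queries and samples therefore reveal nothing, and an entry query reveals at most one sign. We may fix the algorithm's randomness and assume that it reads exactly $m$ distinct signs.

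### 5.1 Adaptivity costs a logarithm per degree

**Lemma 8.** Let $Y_1,\dots,Y_M$ be independent bits, with $M\ge2$. Let $\varphi_e=\varphi_e(Y_e)$ be real, with mean zero and $|\varphi_e|\le2$. A deterministic algorithm adaptively reads distinct bits $e_1,\dots,e_m$. Put $E_t=\{e_1,\dots,e_t\}$. For a family $\mathcal F$ of $r$-element sets, define
$$N_t(\mathcal F)=\#\{S\in\mathcal F:S\subseteq E_t\},\qquad Z_t(\mathcal F)=\sum_{S\in\mathcal F,\ S\subseteq E_t}\ \prod_{e\in S}\varphi_e .$$
Put $K(\mathcal F)=\max_t|Z_t|/\sqrt{N_t}$, with $0/0=0$. For $\gamma=\log_2(2M)$,
$$\|K(\mathcal F)\|_{L^\gamma}\le(12\gamma)^r .$$

*Proof.* We use the Burkholder–Doob inequality [Bur]: for $\gamma\ge2$, a martingale $X$ starting at zero satisfies
$$\Big\|\max_t|X_t|\Big\|_\gamma\le\gamma\,\Big\|\Big(\sum_t(X_t-X_{t-1})^2\Big)^{1/2}\Big\|_\gamma .$$

The case $r=0$ is trivial. For $r\ge1$, let $\mathcal F_e=\{S\setminus\{e\}:e\in S\in\mathcal F\}$ and $K_*=\max_eK(\mathcal F_e)$. By induction,
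$$\|K_*\|_\gamma\le M^{1/\gamma}(12\gamma)^{r-1}\le2(12\gamma)^{r-1}.$$
We have
$$Z_t-Z_{t-1}=\varphi_{e_t}Z_{t-1}(\mathcal F_{e_t}),\qquad N_t-N_{t-1}=N_{t-1}(\mathcal F_{e_t}).$$
Hence $(Z_t-Z_{t-1})^2\le4K_*^2(N_t-N_{t-1})$.

The count $N_t$ is determined before the $t$-th answer is seen. So for each $j=0,\dots,M$, the process
$$Z_t^{(j)}=\sum_{s\le t}\mathbf 1\{N_s\le2^j\}(Z_s-Z_{s-1})$$
is a martingale. Its squared increments sum to at most $4K_*^22^j$. Thus
$$\Big\|2^{-j/2}\max_t|Z_t^{(j)}|\Big\|_\gamma\le2\gamma\|K_*\|_\gamma .$$
Whenever $2^{j-1}<N_t\le2^j$, we have $Z_t=Z_t^{(j)}$. Taking the maximum over $j$ gives
$$\|K(\mathcal F)\|_\gamma\le\sqrt2\,(M+1)^{1/\gamma}\cdot2\gamma\|K_*\|_\gamma\le(12\gamma)^r .\qquad∎$$

**Lemma 9.** A simple graph with $m\ge1$ edges has at most $2(6\sqrt m)^r$ edge sets of size $r$ in which all degrees are even.

*Proof.* Give the vertices independent uniform signs $\sigma_a$, and put $X=\sum_{\{a,a'\}}\sigma_a\sigma_{a'}$, summed over the edges. Then $\|X\|_2=\sqrt m$. Bonami's inequality for degree two, $\|X\|_j\le(j-1)\|X\|_2$ for $j\ge2$, gives $\|X\|_j\le j\sqrt m$ for all $j\ge1$. With $x=1/(6\sqrt m)$,
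$$\sum_{S\text{ even}}x^{|S|}=\mathbb E\prod_{\{a,a'\}}(1+x\sigma_a\sigma_{a'})\le\mathbb Ee^{xX}\le\sum_{j\ge0}(e/6)^j\le2 .\qquad∎$$

### 5.2 The hard distribution

For large $n$, put
$$L=\lceil\log_2n\rceil,\qquad \beta=L^4/\sqrt n,\qquad G=\lfloor n/L^{10}\rfloor .$$
Take a graph with layers $0,\dots,L$. Layer $0$ is a single source, layer $L$ is a single sink, and every other layer has $n$ vertices. Consecutive layers are completely joined.

Fix $\theta\in\{\pm1\}$. Give each vertex $a$ hidden signs $\sigma_a^1,\dots,\sigma_a^G$. They all equal $1$ at the source and $\theta$ at the sink. Elsewhere they are independent and uniform. Given these, each edge $e=\{a,a'\}$ receives an independent sign $Y_e$ with mean
$$\beta\sum_{j=1}^G\sigma_a^j\sigma_{a'}^j,$$
clipped to $[-1,1]$.

Since $\beta^2G\le L^{-2}$, Hoeffding's inequality shows that all these means have magnitude at most $1/2$, except with probability at most $2Ln^2e^{-L^2/8}=n^{-\omega(1)}$. The same holds when one value of $j$ is omitted.

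**Lemma 10.** An algorithm reading $m\le cn^2/L^{20}$ signs distinguishes $\theta=1$ from $\theta=-1$ with advantage $o(1)$.

*Proof.* Flip the $G$ signs of the sink one at a time. For the $j$-th flip, condition on all hidden signs with superscript different from $j$. Let $\mu_e$ be their contribution to the mean of $Y_e$. At a cost of $n^{-\omega(1)}$, assume that all $|\mu_e|\le1/2$.

Let $\mathbb P_0$ be the product law with means $\mu_e$. Put $\varphi_e=Y_e/(1+\mu_eY_e)$. Under $\mathbb P_0$, this has mean zero and magnitude at most $2$. For either value $\pm1$ of the $j$-th sink sign, the likelihood ratio of the transcript with respect to $\mathbb P_0$ is
$$\mathcal L_\pm=\mathbb E_{\sigma^j}\prod_{e=\{a,a'\}\in E_m}(1+\beta\sigma_a^j\sigma_{a'}^j\varphi_e).$$
Expanding the product gives
$$\tfrac12(\mathcal L_+-\mathcal L_-)=\sum_r\beta^rZ_m(\mathcal F_r).$$
Here $\mathcal F_r$ consists of the $r$-edge sets whose odd-degree vertices are exactly the source and the sink.

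Every such set contains a path from source to sink, so $r\ge L$. Identifying the source with the sink keeps the graph simple and makes all degrees of the set even. Lemma 9 therefore gives $N_m(\mathcal F_r)\le2(6\sqrt m)^r$ for every transcript.

Apply Lemma 8, where $\gamma=O(L)$. The total variation distance between the two transcript laws is at most
$$\sum_{r\ge L}\beta^r\,\mathbb E_0|Z_m(\mathcal F_r)|\le\sqrt2\sum_{r\ge L}\big(12\sqrt6\,\gamma\beta m^{1/4}\big)^r .$$
For small $c$, the quantity in parentheses is at most $1/4$. The sum is then $O(n^{-2})$. There are $G\le n$ flips, so the total is $o(1)$. ∎

### 5.3 Encoding $\theta$ in one entry of $p(H)$

Let $Y^{(l)}$ be the sign matrix from layer $l-1$ to layer $l$. For $1\le l<L$, let $Q_l$ be the $n\times G$ matrix of hidden signs in layer $l$, divided by $\sqrt n$. Define
$$v=\frac{Y^{(1)}}{\beta\sqrt{nG}},\qquad w^\top=\frac{Y^{(L)}}{\beta\sqrt{nG}},\qquad M_l=\frac{Y^{(l)}}{\beta n}\quad(2\le l<L).$$
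Both $v$ and $w$ have norm $1/(\beta\sqrt G)=O(L)$.

We use two standard estimates [Ver, Theorems 4.4.5 and 4.6.1]. First, an $n\times n$ matrix with independent, centered, bounded entries has norm $O(\sqrt n)$, except with probability $2e^{-n}$. Second, $\|Q_l^\top Q_l-I\|=O(\sqrt{G/n})$, except with probability $2e^{-G}$. Thus, with probability $1-o(1)$, for all $l$,
$$\|M_l-Q_lQ_{l-1}^\top\|=O(L^{-4}),\qquad \|Q_l^\top Q_l-I\|=O(L^{-5}).$$
It follows that every product of consecutive matrices among $M_2,\dots,M_{L-1}$ has norm at most $2$, and that
$$\|M_{L-1}\cdots M_2-Q_{L-1}Q_1^\top\|=O(L^{-3}).$$

Condition on hidden signs for which no clipping occurs. Then $\mathbb Ev=Q_1\mathbf 1/\sqrt G$, and
$$\mathbb E\|Q_1^\top(v-\mathbb Ev)\|^2\le1/(\beta^2n)=L^{-8}.$$
The same holds for $w$, with $\theta Q_{L-1}$ in place of $Q_1$. Hence, with probability $1-o(1)$,
$$\Phi:=w^\top M_{L-1}\cdots M_2v=\theta+o(1).$$

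Set $M_1=v/L^2$ and $M_L=L^2w^\top$. Define a matrix $B$ by
$$B(x_0,\dots,x_L)=(x_l-M_lx_{l-1})_{l=1}^L,$$
where $x_0,x_L$ are scalars and the other blocks lie in $\mathbb R^n$. Its kernel is spanned by
$$x_\star=(1,\ M_1,\ M_2M_1,\ \dots,\ \Phi).$$
The middle blocks of $x_\star$ have total squared norm $O(1/L)$. So the projector onto $\ker B$ has entry $\theta/2+o(1)$ in position $(x_L,x_0)$.

Deleting the column of $x_0$ leaves a unit block triangular matrix. The blocks of its inverse are products of consecutive $M_l$, each of norm $O(L^3)$. The inverse therefore has norm $O(L^4)$. Thus $B$ has full row rank, and its nonzero singular values are $\Omega(L^{-4})$. Also $\|B\|=O(L^3)$ and $\|B\|_F^2=O(Ln)$.

Given $d\ge C\log^8F$, choose $n=\lfloor(dF)^2/\log^{12}(dF)\rfloor$, so that $L=\Theta(\log dF)$. Let $p$ be the polynomial of Lemma 7 with $\tau=1/100$ and $\delta=C_1L/d$. For a sufficiently large constant $C_1$, its degree is at most $d$. Put
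$$H=\frac{C_2L^5}d\begin{pmatrix}0&B^\top\\B&0\end{pmatrix}.$$
For a sufficiently large constant $C_2$, all nonzero eigenvalues have magnitude at least $2\delta$. Choosing $C$ last ensures that $\delta\le1/2$ and
$$\|H\|=O(L^8/d)\le\tfrac12,\qquad \|H\|_F=O(L^{11/2}\sqrt n/d)\le F .$$

Consequently $p(H)$ is within $1/100$ of the projector onto $(x_\star,0)$. Estimating its $(x_L,x_0)$ entry within $1/4$ reveals $\theta$. By Lemma 10, this takes
$$\Omega(n^2/L^{20})=\Omega\big((dF)^4/\log^{44}(dF)\big)$$
queries. This proves the quartic lower bound in Theorem 2. ∎

## 6. The dependence on accuracy

We use a standard fact about coins. Two $\pm1$ variables whose means lie in $[-\frac12,\frac12]$ and differ by $\Delta$ have KL divergence $O(\Delta^2)$. By the chain rule, these divergences add over adaptive queries.

### 6.1 Completing Theorem 2

Let $H$ be symmetric with entries $\pm F/n$. On and above the diagonal, the signs are independent with mean $\lambda/F$, where $|\lambda|<1$. Let $u=b=\mathbf 1/\sqrt n$ and $p=T_d$. As $n\to\infty$, we have $\|H-\lambda bb^\top\|\to0$ in probability. Hence $\|H\|\to|\lambda|$ and $u^*p(H)b\to T_d(\lambda)$.

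Choose $\vartheta\in(0,\pi)$ with $\cos d\vartheta=0$, and put $\lambda_\pm=\cos(\vartheta\pm2\varepsilon/d)$. For small $\varepsilon$,
$$|T_d(\lambda_+)-T_d(\lambda_-)|=2\sin2\varepsilon>3\varepsilon,\qquad |\lambda_+-\lambda_-|\le\frac{4\varepsilon\sin\vartheta}d .$$
An overlap algorithm distinguishes these two cases. By Pinsker's inequality, it needs $\Omega(d^2F^2/(\varepsilon^2\sin^2\vartheta))$ queries.

Taking $\vartheta=\pi/(2d)$ gives $\Omega(d^4F^2/\varepsilon^2)$ with $\|H\|\le1$. Taking the admissible $\vartheta$ nearest to $\pi/2$ gives $\Omega(d^2F^2/\varepsilon^2)$ with $\|H\|\le1/2$, for $d\ge4$. Together with Section 5, this proves Theorem 2. ∎

### 6.2 Completing Theorem 1

We may assume that $d$ is even. Put $N=\lfloor d^2F^2\rfloor$ and $\Delta=300\varepsilon/\sqrt N$, where $\varepsilon\le1/3000$. Draw $\theta$ uniformly from $\{\pm1\}^N$.

Let $A$ be an $N\times n$ matrix with independent entries $\pm1/\sqrt n$, whose signs in row $i$ have mean $\Delta\theta_i$. Put
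$$H=\frac1{2d}\begin{pmatrix}0&A\\A^\top&0\end{pmatrix},\qquad b=(0,b_0),\qquad b_0=\mathbf 1/\sqrt n,\qquad p=T_d .$$
As $n\to\infty$, in probability,
$$Ab_0\to\Delta\theta,\qquad AA^\top\to(1-\Delta^2)I+\Delta^2\theta\theta^\top .$$
We have $\|H\|_F\le F$. With probability $1-o(1)$, we also have $\|H\|\le1/2$, and the matrix $[\,b_0\ A^\top]$ has least singular value at least $1/2$.

Since $p$ is even, the lower block of $p(H)b$ has the form $p(0)b_0+A^\top z$. The vector $\theta$ is an eigenvector of the limit of $AA^\top$, with eigenvalue $s^2=1+(N-1)\Delta^2\in[1,1.01]$. Therefore $z\to\eta\Delta\theta$, where
$$\eta=\frac{p(s/2d)-p(0)}{s^2},\qquad |\eta|=\frac{1-\cos\big(d\arcsin(s/2d)\big)}{s^2}\ge\frac1{10}.$$

A correct output has lower block $\alpha b_0+A^\top z'$ with $z'$ explicit. The singular value bound gives $\|z'-z\|\le2\varepsilon$. So the signs of $\operatorname{Re}z'/\eta$ differ from $\theta$ in at most $(3\varepsilon)^2/(\eta\Delta)^2\le N/100$ places. Including failed runs, the expected fraction of wrong signs is at most $0.11+o(1)$.

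On the other hand, flipping $\theta_i$ changes the transcript law by a KL divergence of $O(\Delta^2)$ times the expected number of queries to row $i$. By Pinsker's and Jensen's inequalities, the expected fraction of wrong signs is at least $\frac12-O(\sqrt{\Delta^2m/N})$. Hence
$$m=\Omega(N/\Delta^2)=\Omega(d^4F^4/\varepsilon^2).\qquad∎$$

## 7. Scope

The lower bounds concern SQ access, and do not apply to arbitrary preprocessing of the input. The product $F^4/\varepsilon^2$ in Theorem 1 is tied to the explicit output format, while Theorem 2 has no such restriction. We do not determine the overlap complexity when $d$ is smaller than polylogarithmic in $F$. We have not optimized logarithmic factors or analyzed finite-precision arithmetic.
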